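# Blow-up up to the Strauss exponent for the Schrödinger equation with nonlinearity $|u|^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero datum in $L^1\cap L^2(\mathbb R^3)$ leads to finite-time blow-up for $i\partial_tu+\Delta u=|u|^2$, and that Schwartz data of size $\varepsilon$ have lifespan $T_\varepsilon$ with $\log T_\varepsilon\asymp\varepsilon^{-2}$. This answers the small-data global existence problem for this equation in the negative. For the nonlinearity $|u|^p$ on $\mathbb R^d$, we prove that small localized solutions blow up below the Strauss exponent in every dimension, and at that exponent for $d\le9$. The lifespan bounds are sharp for $p>1+2/d$. We also determine exactly when the equation has a nonzero entire weak solution.

## 1. Introduction

Consider $i\partial_tu+\Delta u=\zeta|u|^p$ on $\mathbb R\times\mathbb R^d$, with $p>1$ and $\zeta\in\mathbb C\setminus\{0\}$. Multiplying $u$ by a constant reduces it to
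$$\partial_tu-i\Delta u=|u|^p.\tag{1}$$
The Strauss exponent $p_S\in(1+\frac2d,1+\frac4d)$ is the positive root of
$$\gamma=2+(d+2)p-dp^2.$$
It equals $2$ when $d=3$. For $p<1+4/d$, each $u_0\in L^2$ generates a maximal solution on an interval $(-T_-,T_+)$. If $T_+<\infty$, then $\|u(t)\|_2\to\infty$ as $t\uparrow T_+$, and similarly for $T_-$.

### Previous results

For $p_S<p<(d+2)/(d-2)_+$, data that are small in $H^1\cap L^{1+1/p}$ give global solutions. This goes back to Strauss [St].

For $p\le1+2/d$, Ikeda and Wakasugi [IW] proved blow-up for integrable data under a sign condition on their mean; see also [FO, IS]. For $1+2/d<p<1+4/d$, Ikeda and Inui [II] proved small-data blow-up for data with a signed, non-integrable tail $|x|^{-k}$, $k<2/(p-1)$.

For localized data and $p<p_S$, Miyazaki and Sobajima [MS] excluded scattering to a nonzero free wave, extending work that began with Shimomura [Sh]. Their result does not exclude global solutions and does not cover $p=p_S$.

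It has therefore remained open whether small Schwartz data give global solutions when $1+2/d<p\le p_S$. The best-known case is $d=3$, $p=2$, where Ginibre and Hayashi [GH] proved almost global existence in 1995. Global existence holds for the nonlinearities $u^2$ and $\bar u^2$ [HN, GMS], and for versions of $u\bar u$ weakened at low frequency [W]. For $|u|^2$ itself, the problem is recorded as open in October 2026, even for smooth localized data [BBC].

### New results

Put $p_*=\min\{p_S,\ d/(d-2)_+\}$. Then $p_*=p_S$ for $d\le5$, and $p_*<p_S$ for $d\ge6$.

The first theorem requires no sign or size condition. It is a Schrödinger analogue of John's theorem for the wave equation [J].

**Theorem 1 (all localized solutions blow up).** *Let $1+\frac2{d+2}\le p\le p_*$. If $0\ne u_0\in L^2$ and $\langle x\rangle^2u_0\in L^1$, then $T_+$ and $T_-$ are both finite. If also $1+\frac2d\le p\le2$, it suffices that $0\neq u_0\in L^1\cap L^2$.*

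**Theorem 2 (lifespan).** *Let $0\ne f\in L^1\cap L^2$, and let $T_\varepsilon$ be the forward lifespan for $u_0=\varepsilon f$. For all sufficiently small $\varepsilon>0$ the following hold, with constants depending on $d,p,f$.*

*(a) If $d\ge1$ and $1<p<p_S$, then $T_\varepsilon<\infty$. If also $dp\ge2$, then $T_\varepsilon\le C\varepsilon^{-4p(p-1)/\gamma}$.*

*(b) If $p=p_S$ and $d\le9$, then $T_\varepsilon\le\exp(C\varepsilon^{-p(p-1)})$.*

*(c) Let $f$ be Schwartz and $d\ge1$. Then $T_\varepsilon\ge c\,\varepsilon^{-4p(p-1)/\gamma}$ for $1+\frac2d<p<p_S$, and $T_\varepsilon\ge\exp(c\,\varepsilon^{-p(p-1)})$ for $p=p_S$.*

The case $d=3$, $p=2$ gives the first statement of the abstract.

**Theorem 3 (sharp Liouville theorem).** *Let $d\ge1$ and $p>1$. Equation (1) has a nonzero distributional solution $u\in L^p_{\rm loc}(\mathbb R\times\mathbb R^d)$ if and only if $p>p_*$.*

**Theorem 4 (Strauss's theorem fails at its endpoint).** *Let $d\ge1$, $p=p_S$ and $s\ge0$. There are data in $C_c^\infty$, arbitrarily small in $H^s\cap L^{1+1/p}$, with $T_+<\infty$.*

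We do not know whether Theorem 2(b) holds for $d\ge10$. In those dimensions the data in Theorem 4 need not be multiples of a fixed profile.

### Method

The test function method [MP, IW] bounds the growth of the measure $|u|^p\,dx\,dt$. The idea of comparing this bound with the decay of a free wave comes from [MS], following [ISW]. We add two ingredients.

First, the growth bound alone forces the pairing of $u$ with each Gaussian free wave to converge as $t\to\infty$. No scattering hypothesis is needed.

Second, there are superpositions of these Gaussians whose real part is positive everywhere and which decay fast enough to serve as test functions. Self-similar test functions play a related role for critical wave equations [Z, ISW].

## 2. Preliminaries

Write $U(t)=e^{it\Delta}$ and
$$\nu=d-\frac2{p-1},\quad \delta=\frac d2-\nu,\quad \beta=d+1-\frac{dp}2,\quad q=p+1,\quad \sigma=\frac d2-\frac dq.$$
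Then
$$\beta-\nu=\frac{\gamma}{2(p-1)},\qquad 1-p\sigma=\frac{\gamma}{2(p+1)}.$$
Unless stated otherwise, $1<p\le p_S$, so that $\delta>0$, $\beta>0$ and $\nu\le\beta$. At $p=p_S$ we have
$$\nu=\beta,\qquad \delta=\sigma=1/p,\qquad d-\nu=d/q'.$$
The condition $p\le d/(d-2)_+$ is equivalent to $\nu\le2$.

Equation (1) is invariant under translations and under the time reversal $u\mapsto-\bar u(-t,x)$. It is also invariant under $u\mapsto R^{d-\nu}u(R^2t,Rx)$. This scaling multiplies the spatial $L^2$ norm by $R^\delta$ and $\iint|u|^p$ by $R^{-\nu}$.

We use the standard $L^2$ theory ([T], [C, Chapter 4]). Solutions are unique in $C(I;L^2)\cap X(I)$, where $X(I)=L^{2/\sigma}(I;L^q)$, and they lie locally in every admissible Strichartz space. The theory rests on Strichartz estimates and
$$\big\||u|^p-|v|^p\big\|_{X(I)'}\lesssim|I|^{(p-1)\delta/2}\big(\|u\|_{X(I)}+\|v\|_{X(I)}\big)^{p-1}\|u-v\|_{X(I)}.\tag{2}$$
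In particular, there is $c_0>0$ with the following property. If $n=\|u(t_0)\|_2$ and $\tau^{\delta/2}n\le c_0$, then $u$ exists on $I=[t_0-\tau,t_0+\tau]$, and there
$$\|u(t)-U(t-t_0)u(t_0)\|_2\le C(\tau^{\delta/2}n)^{p-1}n\le \frac n2,\qquad \|u\|_{L^{2+4/d}(I\times\mathbb R^d)}\le Cn.\tag{3}$$

We treat two settings together.

- **(E)** $u\in L^p_{\rm loc}(\mathbb R^{1+d})$ is a distributional solution. We put $M=0$ and $L=\infty$.
- **(C)** $u$ is the forward solution with $u_0\in L^1\cap L^2$, extended by zero to $t<0$. We put $M=\|u_0\|_1$ and fix $L$ with $4L^2<T_+$. We allow $L=\infty$ if $T_+=\infty$.

Let
$$d\mu=|u|^p\,dx\,dt,\qquad \rho=\max(|x|,|t|^{1/2}),\qquad Q_R=\{\rho<R\}.$$
The radius $R$ is always finite.

**Lemma 5.** *For $0<R\le L$,*
$$\mu(Q_R)\lesssim M+R^{-2}\iint_{Q_{2R}}|u|,\qquad \mu(Q_R)\lesssim M+R^\nu.\tag{4}$$
*The constants depend only on $d,p$, and the same bounds hold for spatial translates of $Q_R$. If $\operatorname{Re}u_0\ge0$, then $M$ may be omitted.*

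*Proof.* Take $\chi\in C_c^\infty(Q_2)$ with $0\le\chi\le1$ and $\chi=1$ on $Q_1$. Put $\psi=\chi(t/R^2,x/R)^n$ with an integer $n\ge2p'$. Then
$$\iint\psi\,d\mu=-\operatorname{Re}\int u_0\psi(0)\,dx-\operatorname{Re}\iint u(\partial_t\psi+i\Delta\psi),$$
with no data term in (E). Since $|\partial_t\psi|+|\Delta\psi|\lesssim R^{-2}\psi^{1/p}$, the first bound follows. Young's inequality gives the second, because $d+2-2p'=\nu$. ∎

Summing over translates gives, for each $c>0$ and $R\le L$,
$$\iint_{|t|<R^2}e^{-c|x|^2/R^2}\,d\mu\lesssim_c M+R^\nu.\tag{5}$$
Let $N(R)$ denote this integral for $c=1/8$. Since $\nu<d/2$, a dyadic decomposition in $\rho$ gives
$$\iint_{Q_L}(R+\rho)^{-d/2}\,d\mu\lesssim R^{-\delta}+MR^{-d/2}.\tag{6}$$
This holds for $R\le L$, and for all $R>0$ if $\nu\ge0$.

## 3. Gaussian amplitudes

For $\lambda>0$ consider the free solution
$$\phi_\lambda(t,x)=\lambda^{d/2}(\lambda^2+it)^{-d/2}\exp\Big(-\frac{|x|^2}{4(\lambda^2+it)}\Big)=\lambda^{-d/2}\phi_1(t/\lambda^2,x/\lambda).$$
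Its width $w=(\lambda^2+t^2/\lambda^2)^{1/2}$ satisfies $w\ge|t|^{1/2}$, so
$$|\phi_\lambda|=w^{-d/2}e^{-|x|^2/(4w^2)}\lesssim(w+\rho)^{-d/2}.\tag{7}$$

Put $A_\lambda(t)=\int u(t)\overline{\phi_\lambda(t)}\,dx$. By Lemma 5, the integrals of $|u|^p$ and $|u|$ over $\{|t|<R^2,\ |x|<Z\}$ grow at most polynomially in $Z$. We may therefore test (1) against $\bar\phi_\lambda$, using a spatial cutoff and then removing it. This gives
$$A_\lambda(t_2)-A_\lambda(t_1)=\iint_{t_1<t<t_2}\bar\phi_\lambda\,d\mu.\tag{8}$$
In (E), this holds for times in a set of full measure, first for rational $\lambda$ and then for all $\lambda$ by continuity. We use the representative of $A_\lambda$ that is continuous in $t$.

Define
$$B(\lambda)=A_\lambda(0)+\iint_{Q_L\cap\{t>0\}}\bar\phi_\lambda\,d\mu.$$
By (6) and (7), the integral converges absolutely and $B$ is continuous.

**Lemma 6.** *For $0<\lambda\le R\le L$,*
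$$|A_\lambda(\lambda R)-B(\lambda)|\lesssim R^{-\delta}+MR^{-d/2}.\tag{9}$$
*Moreover,*
$$\int_0^R|A_\lambda(\lambda R)|^p\,d\lambda\lesssim R^{-\beta}N(R).\tag{10}$$
*If $\operatorname{Re}u_0\ge0$, then $M$ may be omitted in (9).*

*Proof.* By (8), the difference in (9) is bounded by the integral of $|\phi_\lambda|\,d\mu$ over two regions.

The first is $Q_L\cap\{t>\lambda R\}$. There $w\ge R$, so (6) and (7) apply.

The second is $\{0<t<\lambda R,\ |x|\ge L\}$, which is empty if $L=\infty$. There $w^2\le2L^2$, so $|\phi_\lambda|\lesssim L^{-d/2}e^{-|x|^2/(16L^2)}$, and (5) applies with radius $L$. This proves (9).

At $t=\lambda R$ we have $R^2\le w^2\le2R^2$. Hölder's inequality therefore gives, for almost every $\lambda\le R$,
$$|A_\lambda(\lambda R)|^p\lesssim R^{1-\beta}\int|u(\lambda R,x)|^pe^{-|x|^2/(8R^2)}\,dx.\tag{11}$$
Integrating with $d\lambda=dt/R$ proves (10). ∎

## 4. Free waves with positive real part

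We use the following pairs $(m,\theta)$:

- (i) $d\le3$: $m=\frac d2-\frac14$ and $\theta=0$.
- (ii) $d\ge4$: $m=2$ and $\theta=0$.
- (iii) $d=6,7,8,9$: $m=\frac52,3,\frac72,\frac{19}5$ respectively, and $\theta=\frac\pi4(m-2)$.

Since $\nu\le d/2-1/p_S$, we have $m>\nu$ in (i) and (iii). Here we use $p_S<4$ for all $d$, $p_S<2$ for $d\ge4$, and $p_S<10/7$ for $d=9$. In (ii), $m>\nu$ exactly when $p<d/(d-2)$, which is automatic for $d=4,5$. Case (iii) is needed only for Theorem 2(b).

Put $a=m/2$, $b=(d-m)/2$, and
$$k(s)=2s^{1-d/2}(s^2-4)^{b-1},\qquad K(t,x)=\int_2^\infty k(s)\phi_s(t,x)\,ds.$$
The kernel $k$ is integrable near $2$, and $k(s)\asymp s^{d/2-m-1}$ for $s\ge3$.

**Lemma 7.** *We have $\operatorname{Re}(e^{i\theta}K)>0$ for $t\ge0$, and*
$$\operatorname{Re}(e^{i\theta}K(t,x))\gtrsim e^{-|x|^2/8}\qquad(0\le t\le1).$$
*When $\theta=0$, the same holds with $t$ replaced by $-t$.*

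*Proof.* For $\operatorname{Re}z>0$ let
$$H(z,x)=\int_0^\infty r^{b-1}(z+r)^{-d/2}e^{-\frac{|x|^2}{4(z+r)}}\,dr=z^{-a}\int_0^1s^{a-1}(1-s)^{b-1}e^{-\frac{s|x|^2}{4z}}\,ds.$$
The two formulas agree for real $z$ by the substitution $s=z/(z+r)$, and hence in general by analyticity. The first shows that $K(t,x)=H(4+it,x)$ and that $H(z+r,\cdot)=e^{r\Delta}H(z,\cdot)$ for $r>0$. The second extends $H$, and this identity, to $z=it\ne0$.

For $t>0$ and $y=|x|^2/(4t)>0$,
$$\operatorname{Re}\big(e^{i\theta}H(it,x)\big)=t^{-a}y^{1-d/2}J(y),$$
where
$$J(y)=\int_0^ys^{a-1}(y-s)^{b-1}\cos\Big(s+\theta-\frac{\pi a}2\Big)ds.$$

It suffices to prove $J\ge0$. Indeed, $J\not\equiv0$, so positivity of the heat kernel then gives $\operatorname{Re}(e^{i\theta}H(1+it,x))>0$ for $t>0$. This also holds at $t=0$, since $|\theta|<\pi/2$. The function is thus bounded below on $\{0\le t\le1,\ |x|\le1\}$, and applying $e^{3\Delta}$ gives the Gaussian lower bound. Negative times follow from $K(-t,x)=\overline{K(t,x)}$.

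*Case (ii).* Here $J(y)=\int_0^y(y-s)^{b-1}\sin s\,ds$. This equals $1-\cos y$ if $b=1$. If $b>1$, integration by parts gives
$$J(y)=(b-1)\int_0^y(y-s)^{b-2}(1-\cos s)\,ds>0.\tag{12}$$

*A bound for the other cases.* In $\int_0^ys^{a-1}(y-s)^{b-1}e^{is}ds$, deform the path to the upward vertical rays from $0$ and from $y$. This yields
$$J(y)\ge\int_0^\infty r^{a-1}\operatorname{Re}\big(e^{i\theta}(y-ir)^{b-1}\big)e^{-r}dr-\int_0^\infty|y+ir|^{a-1}r^{b-1}e^{-r}dr.$$
For $b\le3$ and real $\xi$, Taylor's formula gives
$$|(1-i\xi)^{b-1}-1+i(b-1)\xi|\le\tfrac12|(b-1)(b-2)|\xi^2.$$
Use this in the first integral, and Jensen's inequality in the second when $a>1$. We obtain
$$\begin{aligned}\frac{J(y)}{\Gamma(a)y^{b-1}}\ge{}&\cos\theta+\frac{a(b-1)\sin\theta}{y}-\frac{a(a+1)|(b-1)(b-2)|}{2y^2}\\&-\frac{\Gamma(b)}{\Gamma(a)}\,y^{a-b}\Big(1+\frac{b(b+1)}{y^2}\Big)^{(a-1)_+/2}.\end{aligned}\tag{13}$$

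*Case (i).* Here $(a,b)$ is $(\frac18,\frac38)$, $(\frac38,\frac58)$ or $(\frac58,\frac78)$, so $\Gamma(b)<\Gamma(a)$. For $y\le\pi/2$, the integrand defining $J$ is positive. For $y\ge\pi/2$, the right side of (13) is at least
$$1-0.14y^{-2}-y^{-1/4}\ge1-0.06-0.9>0.$$

*Case (iii).* Here $1<a<b<3$, and $J(y)=\int_0^\infty g(s)\sin s\,ds$ with $g(s)=s^{a-1}(y-s)_+^{b-1}$.

Suppose $y\le2\pi$. If $0<s<\pi$ and $s'=2\pi-s<y$, then $(y-s)/(y-s')\ge s'/s$, so $g(s)\ge g(s')$. Hence $J(y)\ge0$.

Suppose $y\ge2\pi$, and put $\omega=b-a\in(0,1)$. The right side of (13) is at least $\kappa_0+\kappa_1/y-\kappa_2y^{-\omega}$, where
$$\kappa_0=\cos\theta,\qquad \kappa_1=a(b-1)\sin\theta-\frac{a(a+1)|(b-1)(b-2)|}{4\pi},$$
$$\kappa_2=\frac{\Gamma(b)}{\Gamma(a)}\Big(1+\frac{b(b+1)}{4\pi^2}\Big)^{(a-1)/2}.$$
The weighted arithmetic–geometric mean inequality gives $\kappa_0+\kappa_1/y\ge\kappa_3y^{-\omega}$, with $\kappa_3=(\frac{\kappa_0}{1-\omega})^{1-\omega}(\frac{\kappa_1}\omega)^\omega$. Direct evaluation shows that $\kappa_3>\kappa_2$:

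| $d$ | $(a,b)$ | $\kappa_0\ge$ | $\kappa_1\ge$ | $\kappa_2\le$ | $\kappa_3\ge$ |
|---|---|---|---|---|---|
| 6 | (1.25, 1.75) | 0.92 | 0.31 | 1.03 | 1.06 |
| 7 | (1.5, 2) | 0.70 | 1.06 | 1.17 | 1.72 |
| 8 | (1.75, 2.25) | 0.38 | 1.90 | 1.32 | 1.69 |
| 9 | (1.9, 2.6) | 0.15 | 2.58 | 1.64 | 2.02 |

This completes the proof. ∎

In (C), set $\mathcal B=|B|$. In (E), set $\mathcal B=|B|+|B_-|$, where $B_-(\lambda)=\lim_{t\to-\infty}A_\lambda(t)$. In (C) we have $|A_\lambda(0)|\le M\lambda^{-d/2}$. Hence in both settings
$$\Big|\iint_{Q_L}\bar\phi_\lambda\,d\mu\Big|\le\mathcal B(\lambda)+M\lambda^{-d/2}.\tag{14}$$
Put $h(\lambda)=\lambda^\delta\mathcal B(\lambda)$. Let $N_L(R)$ be the integral defining $N(R)$, restricted to $Q_L$.

**Lemma 8.** *Suppose $m>\nu$, and suppose $L=\infty$ or $\nu\ge0$. In (E), suppose also that $\theta=0$. Then*
$$R^{-\nu}N_L(R)\lesssim MR^{-\nu}+\int_2^\infty k(s)s^{-\delta}h(Rs)\,ds.\tag{15}$$
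*The kernel $k(s)s^{-\delta}$ is integrable, and it is $O(s^{\nu-m-1})$ at infinity.*

*Proof.* Put
$$K_R(t,x)=K(t/R^2,x/R)=R^{d/2}\int_2^\infty k(s)\phi_{Rs}(t,x)\,ds.$$
Lemma 7 gives $N_L(R)\lesssim|\iint_{Q_L}\bar K_R\,d\mu|$. Since $m>\max(\nu,0)$, estimates (6) and (7) justify Fubini's theorem. Now apply (14). ∎

## 5. Global solutions: Theorems 1 and 3

**Proposition 9.** *Let $1<p\le p_*$ and $L=\infty$. In either setting, $\mathcal B\equiv0$ and $\mu(\mathbb R^{1+d})\lesssim M$.*

*Proof.* We use $K$ from case (i) or (ii).

*Step 1: $\mathcal B\equiv0$.* Lemma 6 and Fatou's lemma, together with time reversal in (E), give
$$\int_0^\infty\mathcal B(\lambda)^p\,d\lambda\lesssim\liminf_{R\to\infty}R^{-\beta}N(R).\tag{16}$$
If $p<p_S$, the right side vanishes by (5).

If $p=p_S$, then $d\le5$ and $m>\nu=\beta>0$. The right side of (16) is finite by (5). Since $p\delta=1$, this says that $h\in L^p(d\lambda/\lambda)$. By (15) and Minkowski's inequality, $R^{-\nu}N(R)$ belongs to $L^p((1,\infty),dR/R)$. Its lower limit at infinity is therefore zero. So the right side of (16) vanishes in this case too.

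*Step 2: the case $\nu<2$.* Here $m>\nu$, and (15) now gives $N(R)\lesssim M$. Let $R\to\infty$.

*Step 3: the case $\nu=2$.* Here $d\ge6$ and $m=2$. For $Z\ge3R$ let
$$K_R^Z=R^{d/2}\int_2^{Z/R}k(s)\phi_{Rs}\,ds.$$
By (14) and Step 1, $|\iint\overline{K_R^Z}\,d\mu|\lesssim M$. By (7),
$$|K_R-K_R^Z|\lesssim(R/Z)^2,\qquad |K_R^Z|\lesssim(R/Z)^2(Z/\rho)^{d/2}.$$
Use the first bound on $Q_Z$ and the second outside it. With $E(Z)=Z^{-2}\mu(Q_Z)$, we obtain
$$\iint_{Q_Z}\operatorname{Re}K_R\,d\mu\lesssim M+R^2\sum_{j\ge0}2^{j(2-d/2)}E(2^jZ).\tag{17}$$
By (4), $E$ is bounded on $[1,\infty)$. Hence $\iint\operatorname{Re}K\,d\mu<\infty$.

We claim that $E(Z)\to0$ as $Z\to\infty$. By (12),
$$\operatorname{Re}H(it,x)=\frac{4(b-1)}{|x|^2}\int_0^1(1-s)^{b-2}(1-\cos ys)\,ds,\qquad y=\frac{|x|^2}{4|t|}.$$
The integral is positive and continuous for $y>0$, and has a positive limit as $y\to\infty$. Fix $0<\eta<1$. Applying $e^{4\Delta}$, we find that $\operatorname{Re}K\ge c_\eta Z^{-2}$ on $Q_{2Z}\cap\{|x|\ge\eta Z\}$ for large $Z$. Since $\operatorname{Re}K$ is $\mu$-integrable,
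$$\mu(Q_{2Z}\cap\{|x|\ge\eta Z\})=o(Z^2).$$
In the first bound of (4), split the integral at $|x|=\eta Z$ and apply Hölder's inequality to each part. This gives $\limsup E(Z)\lesssim\eta^{d/p'}$, which proves the claim.

Letting $Z\to\infty$ in (17) now gives $N(R)\lesssim M$. Finally let $R\to\infty$. ∎

### Proof of Theorem 3

For $p\le p_*$, Proposition 9 with $M=0$ gives $u=0$.

If $d\ge3$ and $p>d/(d-2)$, then $\nu>2$. The function $u=-ic|x|^{-2/(p-1)}$, with $c^{p-1}=(d-\nu)(\nu-2)$, is a stationary solution in $L^p_{\rm loc}$.

If $p_S<p\le d/(d-2)_+$, then $\sigma<1<p\sigma$, and Strauss's argument applies. We have $\|U(t)\|_{L^{q'}\to L^q}\lesssim|t|^{-\sigma}$ and
$$\int_{\mathbb R}|t-s|^{-\sigma}\langle s\rangle^{-p\sigma}ds\lesssim\langle t\rangle^{-\sigma}.$$
For small nonzero Schwartz data, the Duhamel map is therefore a contraction on a small ball for the norm $\sup_{t\in\mathbb R}\langle t\rangle^\sigma\|u(t)\|_q$. Its fixed point is a nonzero entire solution. ∎

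### Proof of Theorem 1

The hypotheses imply $-2\le\nu\le2$. By time reversal it suffices to exclude $T_+=\infty$. Suppose that $T_+=\infty$. By Proposition 9, $\mu$ is finite and $B\equiv0$.

*Step 1: a moment bound.* Assume $\langle x\rangle^2u_0\in L^1$. The identity $B(\lambda)=0$ reads
$$\iint\bar\phi_1(t/\lambda^2,x/\lambda)\,d\mu=-\int u_0e^{-|x|^2/(4\lambda^2)}dx.$$
Subtracting it from its limit as $\lambda\to\infty$ gives
$$\iint\big(1-\bar\phi_1(t/\lambda^2,x/\lambda)\big)\,d\mu=O(\lambda^{-2}).\tag{18}$$
Let $D(t,x)=\min(1,t^2+|x|^2)$. For $t\ge0$, the formula for $\phi_1$ shows that
$$1-\operatorname{Re}\phi_1\ge1-|\phi_1|\gtrsim D,\qquad \operatorname{Im}\bar\phi_1=\tfrac d2\,t\,\mathbf 1_{t\le1}+O(D).$$
The real part of (18) gives $\iint D(t/\lambda^2,x/\lambda)\,d\mu\lesssim\lambda^{-2}$. The imaginary part then gives $\iint_{t\le\lambda^2}t\,d\mu\lesssim1$. By Fatou's lemma,
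$$\iint(t+|x|^2)\,d\mu<\infty.\tag{19}$$

*Step 2: a lower bound for the $L^2$ norm.* By uniqueness, $u(t)\ne0$ for all $t$. Put $\tau(t)=(c_0/\|u(t)\|_2)^{2/\delta}$. If $\tau(t)>t$, then (3), applied backwards from $t$, gives $\|u_0\|_2\le2c_0t^{-\delta/2}$. This is false for large $t$. Hence, for large $t$,
$$\tau(t)\le t,\qquad \|u(t)\|_2\ge c_0t^{-\delta/2}.$$

*Step 3: the case $p>2$.* Since $4/(p-2)>d$, Hölder's inequality gives
$$\int(t+|x|^2)|u(t)|^p\,dx\gtrsim t^{1+d/2-dp/4}\|u(t)\|_2^p\gtrsim t^{\nu/2}$$
for large $t$. As $\nu\ge-2$, this contradicts (19).

*Step 4: the case $p\le2$.* We claim that
$$\mu\big([t,t+\tau(t)]\times\mathbb R^d\big)\gtrsim\tau(t)^{\nu/2}.$$
By scaling we may assume $\tau(t)=1$. On this slab, (3) bounds the space-time $L^2$ norm below by $c_0/2$, and the $L^{2+4/d}$ norm above by $Cc_0$. Interpolation then bounds the $L^p$ norm below, proving the claim.

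Take $t_0$ large and put $t_{j+1}=t_j+\tau(t_j)$. Since $\tau$ is positive and continuous, $t_j\to\infty$. Using $\nu\le2$ and $\tau(t_j)\le t_j$, we get
$$\mu\big([t_j,t_{j+1}]\times\mathbb R^d\big)\gtrsim(t_{j+1}-t_j)\,t_j^{\nu/2-1},\qquad t_{j+1}\le2t_j.$$
Therefore $\iint t\,d\mu\gtrsim\int_{t_0}^\infty t^{\nu/2}dt=\infty$, contradicting (19).

If $p\ge1+2/d$, then $\nu\ge0$, and the same bounds show that $\mu$ has infinite mass. This contradiction does not use Step 1, so $u_0\in L^1\cap L^2$ suffices. ∎

## 6. Upper bounds for the lifespan

Let $u_0=\varepsilon f$. Take a finite $L\ge2$ with $4L^2<T_\varepsilon$. We bound $L$, with constants that may depend on $f$.

Since $e^\Delta f\not\equiv0$, after a translation there is a nontrivial interval $\Lambda\subset[1,2]$ on which $|A_\lambda(0)|\gtrsim\varepsilon$. Put $R_0=\varepsilon^{-3/(2\delta)}$. Then $R_0^{\delta/2}\varepsilon=\varepsilon^{1/4}$, so (3) gives
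$$A_\lambda(t)=A_\lambda(0)+o(\varepsilon)\qquad(0\le t\le2R_0),$$
uniformly for $\lambda\in\Lambda$. For $R\ge R_0$, the error in (9) is $O(\varepsilon^{3/2}+\varepsilon R_0^{-d/2})=o(\varepsilon)$. Consequently, for small $\varepsilon$ and $\lambda\in\Lambda$,
$$|A_\lambda(\lambda L)|\gtrsim\varepsilon,\qquad\text{and}\qquad |B(\lambda)|\gtrsim\varepsilon\ \text{ if }L\ge R_0.\tag{20}$$

### Proof of Theorem 2(a)

By (20), (10) and (5), $\varepsilon^pL^\beta\lesssim L^\nu+\varepsilon$. Thus
$$L\lesssim\varepsilon^{-2p(p-1)/\gamma}+\varepsilon^{-(p-1)/\beta},$$
and $T_\varepsilon<\infty$. Since $2p\beta-\gamma=dp-2$, the first term dominates when $dp\ge2$. ∎

### Proof of Theorem 2(b)

We may assume $L\ge R_0$. Choose $K$ from Section 4 with $m>\nu$. Recall that $\nu=\beta>0$ and $p\delta=1$. By (6) and (7), $h\lesssim1$ on $[1,\infty)$. Define
$$Y(r)=\int_1^r|B(\lambda)|^p\,d\lambda=\int_1^rh(\lambda)^p\,\frac{d\lambda}\lambda.$$
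By (20), $Y(2)\ge c\varepsilon^p$. Lemma 6 gives
$$Y(r)\lesssim R^{-\nu}N(R)+r/R\qquad(1\le r\le R\le L).\tag{21}$$
In particular $Y(L)\le C_0$, with $C_0$ independent of $\varepsilon$ and $L$.

By (5) with $c=1/16$,
$$N(R)-N_L(R)\lesssim e^{-L^2/(16R^2)}R^\nu\lesssim R^{\nu}\,(R/L).$$
Put $\alpha=\min(1,\nu,m-\nu)>0$. Combining the last bound with (21) and (15), we obtain
$$Y(r)\le C\int_2^Sk(s)s^{-\delta}h(Rs)\,ds+CS^{-\alpha}\tag{22}$$
whenever $r\ge1$, $S\ge3$ and $rS\le R\le L/S$.

Suppose $Y(r)\ge\eta$, where $0<\eta\le C_0$. Choose $S=C_1\eta^{-1/\alpha}$, with $C_1$ so large that $S\ge3$ and the last term of (22) is at most $\eta/2$. Let $\ell>0$ and $r'=rS^2e^\ell$. If $r'\le L$, take the $L^p(dR/R)$ norm of (22) over $[rS,rSe^\ell]$. Minkowski's inequality gives
$$\eta^p\ell\le C_2Y(r').$$
Choose $\ell=2C_2\eta^{1-p}$. Since $\eta\le C_0$, we have $\log S\lesssim\eta^{1-p}$. We have thus found $r'>r$ such that
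$$\log(r'/r)\le C_3\eta^{1-p},\qquad\text{and either } r'>L\ \text{ or }\ Y(r')\ge2\eta.$$

Iterate, starting from $r=2$ and $\eta=c\varepsilon^p$. Since $Y(L)\le C_0$, the alternative $r'>L$ must eventually occur. Hence
$$\log L\le\log2+C_3\sum_{j\ge0}(2^jc\varepsilon^p)^{1-p}\lesssim\varepsilon^{-p(p-1)}.\qquad∎$$

## 7. Lower bounds: proof of Theorem 2(c)

Write $u=u_{\rm lin}+v$ with $u_{\rm lin}=\varepsilon U(t)f$. Split $|u|^p=G_1+G_2$, where $G_1$ is the restriction of $|u|^p$ to $\{|v|\le|u_{\rm lin}|\}$. Then
$$v(t)=\int_0^tU(t-s)(G_1+G_2)(s)\,ds,\qquad |G_2|\lesssim|v|^p.$$
Linear decay gives
$$\|G_1(s)\|_r\lesssim\varepsilon^p\langle s\rangle^{d/r-dp/2}\qquad(r\ge1,\ pr\ge2).\tag{23}$$

**The case $1+2/d<p<p_S$.** Put $\vartheta=1-p\sigma>0$. The dispersive and Strichartz estimates give
$$\|U(t)g\|_{L^p(0,T;L^q)}\lesssim T^{\vartheta/p}\min\big(\|g\|_{q'},\,T^{\sigma/2}\|g\|_2\big).$$
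Since $(p+1)\sigma=d(p-1)/2>1$,
$$\int_0^\infty\min\big(s^{-p\sigma},\,T^{\sigma/2}s^{-(p+1)\sigma}\big)ds\lesssim T^{\vartheta/2}.$$
Let $W(t)=\|v\|_{L^p(0,t;L^q)}$ for $t<\min(T,T_\varepsilon)$. Minkowski's inequality and (23) yield
$$W\le CT^{\vartheta/p}\big(\varepsilon^pT^{\vartheta/2}+W^p\big).$$
By continuity, $W^p\le\varepsilon^pT^{\vartheta/2}$ throughout this interval, provided that
$$\varepsilon^{p(p-1)}T^{\vartheta(p+1)/2}=\varepsilon^{p(p-1)}T^{\gamma/4}$$
is sufficiently small.

This bound excludes $T_\varepsilon\le T$. Indeed, on $I=[t_0,t_1]\subset[0,T_\varepsilon)$, Strichartz and Hölder give
$$\|u\|_{L^\infty(I;L^2)\cap X(I)}\lesssim\|u(t_0)\|_2+\|u\|^{p-1}_{L^{(p-1)/(1-\sigma)}(I;L^q)}\|u\|_{X(I)}.$$
As $(p-1)/(1-\sigma)\le p$, the last term can be absorbed when $t_0$ is close to $T_\varepsilon$. The $L^2$ norm would then stay bounded, contrary to the blow-up alternative.

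**The case $p=p_S$.** By persistence of $H^1$ regularity [C, §5.2], $u\in C([0,T_\varepsilon);H^1)$, and $H^1\subset L^q$. Therefore
$$W(t)=\sup_{0\le s\le t}\langle s\rangle^\sigma\|v(s)\|_{L^{q,\infty}}$$
is continuous, with $W(0)=0$.

By real interpolation, $U(t)$ maps $L^{q',\infty}$ to $L^{q,\infty}$ with norm $O(|t|^{-\sigma})$. Since $p\sigma=1$, the contribution of $G_2$ to $\|v(t)\|_{L^{q,\infty}}$ is at most
$$CW(t)^p\int_0^t(t-s)^{-\sigma}\langle s\rangle^{-1}ds\lesssim\langle t\rangle^{-\sigma}\log(2+t)\,W(t)^p.$$

We claim that $G_1$ contributes $O(\varepsilon^p\langle t\rangle^{-\sigma})$. For $t\le2$, and for the part $s\ge t/2$ of the integral, this follows from (23) with $r=q'$.

For the remaining part, fix a small $\eta>0$ and define $q_\pm$ by $d/q_\pm=d/q\mp\eta$. For $s<t/2$,
$$\|U(t-s)G_1(s)\|_{q_\pm}\lesssim\varepsilon^pt^{-\sigma\mp\eta}s^{-1\pm\eta}.$$
Given $z>0$, split the integral at $s=\min(zt,t/2)$. This writes it as $g_++g_-$ with $\|g_\pm\|_{q_\pm}\lesssim\varepsilon^pt^{-\sigma}z^{\pm\eta}$. Since $(L^{q_+},L^{q_-})_{1/2,\infty}=L^{q,\infty}$, the claim follows.

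We have shown that
$$W(t)\le C\varepsilon^p+C\log(2+t)W(t)^p.$$
Hence $W(t)\le2C\varepsilon^p$ as long as $\log(2+t)\le c\varepsilon^{-p(p-1)}$.

On this interval, $|u|^{p-1}$ is bounded in $L^n+L^\infty$ for any fixed $n$ with $\max(1,d/2)<n<q/(p-1)$. Regard (1) as a linear equation with a potential of this modulus. Strichartz estimates for the pairs $(\infty,2)$ and $(4n/d,\,2n/(n-1))$, applied on intervals of a fixed small length, bound the $L^2$ norm. So blow-up cannot occur there. ∎

## 8. Proof of Theorem 4

By Theorem 2(b) we may assume $d\ge10$. Then $p=p_S$ satisfies $p^2<p+1$. We superpose many distant bumps of different scales.

Fix a nonzero $f\in C_c^\infty$ with $f\ge0$, and let $v$ be the solution with datum $\varepsilon f$, with $\varepsilon$ small. If $v$ blows up forward in time, then $\varepsilon f$ is the required datum. Otherwise put
$$v_j(t,x)=2^{-j(d-\nu)}v(4^{-j}t,2^{-j}x),\qquad u_0(x)=\sum_{j=1}^nv_j(0,x-x_j),$$
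where $n=\lceil C_*\varepsilon^{-p}\rceil$. The constant $C_*$ is chosen below, and the points $x_j$ are far apart.

The summands have disjoint supports, and the $L^{q'}$ norm is scale invariant. Thus
$$\|u_0\|_{H^s}\lesssim\varepsilon\sum_j2^{-j\delta}\lesssim\varepsilon,\qquad \|u_0\|_{q'}\lesssim\varepsilon n^{1/q'}\lesssim_{C_*}\varepsilon^{1-p^2/(p+1)}.$$
Both norms tend to zero with $\varepsilon$. It remains to prove that the solution $u$ with datum $u_0$ blows up.

Put $R_0=\varepsilon^{-3/(2\delta)}$, $I=[0,2\cdot4^nR_0]$ and $\tilde u=\sum_jv_j(t,x-x_j)$. Keep $\varepsilon$ fixed and let $\min_{i\ne j}|x_i-x_j|\to\infty$. Then $\tilde u$ stays bounded in $X(I)$, and
$$|\tilde u|^p-\sum_j|v_j(t,x-x_j)|^p\to0\quad\text{in }X(I)'.$$
This convergence is immediate for functions with compact spatial support, and follows in general by density and (2). Apply Strichartz estimates and (2) on finitely many short subintervals of $I$, whose number does not depend on the $x_j$. It follows that $u$ exists on $I$ for large separations, and that $u-\tilde u\to0$ in $L^\infty(I;L^2)$.

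Let $A^j_\lambda$ be the amplitude of $u$ defined with Gaussians centered at $x_j$. Since $f\ge0$, estimate (3) shows that the amplitude of $v$ at time $\lambda R_0$ has modulus $\gtrsim\varepsilon$ for all $\lambda\in[1,2]$. By scaling and the convergence just proved, we can fix the $x_j$ so that
$$|A^j_\lambda(\lambda2^jR_0)|\ge c\,\varepsilon2^{-j\delta}\qquad(2^j\le\lambda\le2^{j+1},\ 1\le j\le n),$$
with $c>0$ depending only on $d$ and $f$.

Suppose that $T_+=\infty$. Since $u_0\ge0$, estimates (5) and (9) hold without $M$. For $R\ge2^jR_0$, the error in (9) is $O(\varepsilon^{3/2}2^{-j\delta})$. Hence $|A^j_\lambda(\lambda R)|\gtrsim\varepsilon2^{-j\delta}$ for the same $j,\lambda$ and all large $R$.

Take also $R\ge\max_j|x_j|$, so that $e^{-|x-x_j|^2/(8R^2)}\lesssim e^{-|x|^2/(32R^2)}$. Integrate (11), centered at $x_j$, over $\lambda\in[2^j,2^{j+1}]$. The corresponding time intervals have disjoint interiors. Summing over $j$, and using $p\delta=1$ and $\beta=\nu$, we obtain
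$$n\varepsilon^p\lesssim\sum_{j=1}^n\int_{2^j}^{2^{j+1}}|A^j_\lambda(\lambda R)|^p\,d\lambda\lesssim R^{-\nu}N(2R)\lesssim1.$$
The constants depend only on $d$ and $f$. This is a contradiction when $C_*$ is large. ∎
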